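\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}
\theoremstyle{plain}
\newtheorem*{theo}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}

\begin{document}
\title{Word length and distance in a hyperbolic space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that pseudo-Anosov elements are exponentially generic for every finite generating set of the mapping class group. The result extends to all finitely generated acylindrically hyperbolic groups, and every word metric on such a group is growth tight and has purely exponential growth.
\end{abstract}

\maketitle

\section{Introduction}

A finite symmetric generating set of a group $G$ defines a \emph{word length} $|g|$ on $G$. Let $\beta(n)$ be the number of elements of length at most $n$. This function is submultiplicative, so the \emph{growth rate} $v=\lim\frac1n\log\beta(n)$ exists and $\beta(n)\geq e^{vn}$. Assume that $v>0$. We call a subset of $G$ \emph{negligible} if for some $c,C>0$ and all $n$ it contains at most $Ce^{(v-c)n}$ elements of length $n$. The complement of a negligible set is \emph{exponentially generic}.

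The growth of $G$ is \emph{purely exponential} if $\beta(n)e^{-vn}$ is bounded. Following Grigorchuk and de la Harpe \cite{GH97}, the word metric is \emph{growth tight} if for every infinite normal subgroup $N$, the growth rate of $G/N$ for the induced generating set is smaller than $v$.

Let $G$ act by isometries on a hyperbolic geodesic metric space $(X,d_X)$ with basepoint $o$. An element $\varphi$ is \emph{loxodromic} if its translation length $\ell(\varphi)=\lim\frac1k d_X(o,\varphi^ko)$ is positive. It is a \emph{WPD element} if in addition, for every $r>0$ and all large $k$, only finitely many elements of $G$ move both $o$ and $\varphi^ko$ by at most $r$. The group $G$ is \emph{acylindrically hyperbolic} if it is not virtually cyclic and admits an action with a WPD element \cite{O16}. The basic example is the mapping class group of a non-exceptional surface of finite type, acting on the curve graph. Here the loxodromic elements are the pseudo-Anosov classes \cite{MM99}, and they are WPD \cite{BF02}. The same holds for the fully irreducible elements of ${\rm Out}(F_r)$, $r\geq3$, acting on the free factor graph \cite{BF14}.

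Counting in $G$ is well understood if the Cayley graph is hyperbolic \cite{Co93,AL02,CK02} or, more generally, contains a strongly contracting element \cite{Y14,ACT15,Y19,Y20,GY22}. For an arbitrary generating set of a mapping class group this theory is not known to apply. Rafi and Verberne \cite{RV21} found a word metric in which a pseudo-Anosov axis is not strongly contracting, and in which geodesics do not project to uniform unparametrized quasi-geodesics in the curve graph.

Farb \cite{F06} conjectured that the proportion of pseudo-Anosov elements in large balls nevertheless tends to one. Choi proved this for every generating set, with an error which decays faster than any power of the radius \cite{C25a}. He also established genericity for all acylindrically hyperbolic groups \cite{C25b}. Exponential genericity and growth tightness have been obtained for special generating sets of the mapping class group \cite{C24,DMZ24}. As far as we know, both remained open for general generating sets.

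In this note we remove all assumptions on the generating set. Denote by $\gamma(n)$ the number of conjugacy classes which contain an element of length at most $n$.

\begin{theo}
Let $G$ be an acylindrically hyperbolic group, equipped with any finite symmetric generating set.
\begin{enumerate}
\item For every action of $G$ on a hyperbolic geodesic metric space with a WPD element there is a number $\lambda>0$ such that the set $\{g\mid \ell(g)\leq\lambda|g|\}$ is negligible.
\item The word metric is growth tight.
\item The growth of $G$ is purely exponential.
\item There is a number $\theta>1$ such that $\theta^{-1}e^{vn}/n\leq\gamma(n)\leq\theta e^{vn}/n$ for all $n\geq1$.
\end{enumerate}
\end{theo}

Thus in every Cayley graph of the mapping class group, the proportion of elements in the ball of radius $n$ which are not pseudo-Anosov decays exponentially with $n$. The same is true for the elements of ${\rm Out}(F_r)$ which are not fully irreducible. The coefficients of an algebraic power series cannot satisfy the bounds in (4) (Theorem D of \cite{Fl87}, used in this way in \cite{AC17}). Hence the conjugacy growth series of an acylindrically hyperbolic group is transcendental for every finite generating set.

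Our count of local progress along a geodesic resembles the method by which Hamenst\"adt \cite{H11} estimates distance in the curve graph. She cuts a Teichm\"uller geodesic into windows and finds in each of them either definite progress or a witness which is pinned to a geodesic in the curve graph. Witnesses from separated windows are distinct, so their number bounds the distance from below. We work along word geodesics, with translates of a segment of a WPD axis as witnesses. Two things can now go wrong: a window may contain few witnesses, and its witnesses may be lost through backtracking. We show that each of these failures lowers the growth rate. For backtracking the reason is that a lost witness can be predicted either from the past of the window or from its future.

The idea of inserting elements into words in order to compare growth goes back to \cite{AL02,S02}, and Choi \cite{C25a,C25b} uses it in the present setting. Lemma \ref{extend} is a version of Yang's extension lemma \cite{Y19}. Lemma \ref{cross} is a form of the superlinear divergence of WPD elements \cite{Si16,C25b}, and the count of conjugacy classes follows the pattern of \cite{CK02,GY22}. The main new step is Proposition \ref{many}. All our constants depend on the generating set.

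\section{Word geodesics and the hyperbolic space}

Let $G$ be a finitely generated group which is not virtually cyclic and acts on $X$ with a WPD element $\varphi$. Then $G$ contains a free group of rank two, so $v>0$. We use repeatedly that for every $\zeta>0$ the function $\beta(n)e^{-(v+\zeta)n}$ is bounded.

For $g,h\in G$ put $d(g,h)=d_X(go,ho)$ and $\|g\|=d(1,g)$. Choose $L\geq1$ so that $\|g\|\leq L|g|$ for all $g$. We call $|g^{-1}h|$ the \emph{word distance} between $g$ and $h$. For each $g$ of length $n$ we fix a word geodesic $1=g_0,g_1,\dots,g_n=g$.

The Gromov product
\[(x|y)_p=\tfrac12\bigl(d(p,x)+d(p,y)-d(x,y)\bigr)\]
is $1$-Lipschitz in each of its three arguments and satisfies $(x|y)_p+(p|y)_x=d(p,x)$. We omit the subscript if $p=1$. By hyperbolicity there is a number $\delta\geq1$ such that
\begin{equation}\label{hyp}
(x|z)_p\geq\min\{(x|y)_p,(y|z)_p\}-\delta .
\end{equation}

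Call $x_0,\dots,x_m$ an \emph{$A$-chain} if $(x_{i-1}|x_{i+1})_{x_i}\leq A$ and $d(x_i,x_{i+1})>2A+4\delta$ for all $i$. The usual induction with (\ref{hyp}) shows that an $A$-chain satisfies
\begin{equation}\label{chain}
(x_i|x_k)_{x_j}\leq A+2\delta\quad\text{for }i\leq j\leq k .
\end{equation}
In particular $d(x_0,x_j)$ is strictly increasing in $j$. Applied to the powers of an element $g$, this gives
\begin{equation}\label{trans}
\ell(g)\geq\|g\|-2(g|g^{-1})-4\delta .
\end{equation}

There are conjugates $\psi_1,\psi_2$ of $\varphi$ such that $\varphi,\psi_1,\psi_2$ are pairwise independent, i.e. have disjoint pairs of fixed points at infinity \cite{BF02}. Choose $A\geq\delta$ so that $(x|y)\leq A-\delta$ whenever $x,y$ are powers of two different ones of these three elements. Let $a_i$ be a power of $\psi_i$ with $\|a_i\|\geq10A$, and put $\kappa=A+8\delta$. Finally let $f$ be a power of $\varphi$ such that $\|f\|\geq10\kappa$ and such that the set
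\[\{g\in G\mid \|g\|\leq10\kappa,\ d(f,gf)\leq10\kappa\}\]
is finite. Denote its cardinality by $\nu$.

\begin{lemma}\label{extend}
For every $w\in G$ there are $a,a'\in\{a_1,a_2\}$ such that $\hat w=awa'$ satisfies $\|\hat w\|\geq9A$, $(\hat w|f^{-1})\leq A$ and $(\hat w^{-1}|f)\leq A$.
\end{lemma}

\begin{proof}
By (\ref{hyp}) we can choose first $a'$ with $(w^{-1}|a')\leq A$ and then $a$ with $(a^{-1}|wa')\leq A$. It follows that
\begin{align*}
(\hat w|a)&=\|a\|-(a^{-1}|wa')\geq9A,\\
((wa')^{-1}|a'^{-1})&=\|a'\|-(w^{-1}|a')\geq9A,\\
(\hat w^{-1}|(wa')^{-1})&=\|wa'\|-(a^{-1}|wa')\geq8A .
\end{align*}
Thus $\|\hat w\|\geq9A$ and $(\hat w^{-1}|a'^{-1})\geq7A$. Since $(a|f^{-1})$ and $(a'^{-1}|f)$ are at most $A-\delta$, the two remaining inequalities follow from (\ref{hyp}).
\end{proof}

We fix one such $\hat w$ for each $w$.

Let $0\leq k\leq6$ and $u\in G$. We say that $p\in G$ is \emph{$k$-behind} $u$ if
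\[(p|uf)_u\leq A+(k+2)\delta,\]
and that $q\in G$ is \emph{$k$-ahead} of $u$ if
\[(u|q)_{uf}\leq A+(k+2)\delta .\]
Since $\|f\|>2\kappa$, no element is both behind and ahead of $u$. If $p$ is $k$-behind and $q$ is $k$-ahead of $u$, then $u$ is a \emph{$k$-mark} of the ordered pair $(p,q)$, and $d(p,u)$ is its \emph{position}. Geometrically, the segment from $uo$ to $ufo$ runs along a geodesic from $po$ to $qo$. These notions are invariant under left translation, and a $k$-mark is also a $k'$-mark for $k'\geq k$.

Marks can be produced at will. For $w_0,\dots,w_m\in G$ put
\begin{equation}\label{product}
h=\hat w_0f\hat w_1f\cdots f\hat w_m,\qquad u_j=\hat w_0f\cdots f\hat w_{j-1}\quad(1\leq j\leq m).
\end{equation}
By Lemma \ref{extend}, the sequence $1,u_1,u_1f,\dots,u_m,u_mf,h$ is an $A$-chain. Therefore $u_1,\dots,u_m$ are $0$-marks of $(1,h)$ with strictly increasing positions.

The next lemma shows that the number of marks of a pair gives a lower bound for its distance. Put $\nu_1=\nu(3\|f\|+1)$.

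\begin{lemma}\label{marks}
Let $p,q,x\in G$.
\begin{enumerate}
\item Every $6$-mark $u$ of $(p,q)$ satisfies $(p|q)_u\leq2\kappa$, $d(p,u)\leq d(p,q)$ and $d(u,q)\leq d(p,q)+\|f\|$.
\item At most $\nu(r+1)$ of the $6$-marks of $(p,q)$ have their position in a given interval of length $r$. In particular, there are at most $\nu(d(p,q)+1)$ of them altogether.
\item Let $k\leq5$ and let $u$ be a $k$-mark of $(p,q)$. If $(x|q)_p\leq d(p,u)-\|f\|$ then $x$ is $(k+1)$-behind $u$. If $(x|q)_p\geq d(p,u)+2\|f\|$ then $x$ is $(k+1)$-ahead of $u$.
\item For $k\leq 5$, all but at most $\nu_1$ of the $k$-marks of $(p,q)$ are $(k+1)$-marks of $(p,x)$ or of $(x,q)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $u$ be a $k$-mark of $(p,q)$ and write $b=A+(k+2)\delta\leq\kappa$. If $(y|uf)_u>b+\delta$ for some $y\in G$, then (\ref{hyp}) gives
\begin{equation}\label{between}
(p|y)_u\leq b+\delta,\quad\text{that is,}\quad (u|y)_p\geq d(p,u)-b-\delta .
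\end{equation}
This applies to $y=q$ because $(q|uf)_u\geq\|f\|-\kappa$. Hence $d(p,q)\geq d(p,u)+d(u,q)-4\kappa$. As $d(u,q)\geq\|f\|-\kappa$, we obtain (1). By symmetry we also have $(p|q)_{uf}\leq b+\delta$.

Let $u,u'$ be $6$-marks whose positions differ by at most one. Then (\ref{between}) for $y=q$ and (\ref{hyp}) yield $d(u,u')\leq1+2\kappa+4\delta$. The numbers $d(p,uf)$ and $d(p,u'f)$ differ by at most $1+2\kappa$, so in the same way $d(uf,u'f)\leq1+4\kappa+4\delta\leq10\kappa$. There are thus at most $\nu$ possibilities for $u^{-1}u'$. This shows (2).

If $x$ is not $(k+1)$-behind $u$, then (\ref{between}) holds for $y=x$ and for $y=q$, and hence
\[(x|q)_p\geq d(p,u)-b-2\delta>d(p,u)-\|f\|.\]
Symmetrically, if $x$ is not $(k+1)$-ahead of $u$ then $(x|p)_q\geq d(q,uf)-b-2\delta$, and so
\[(x|q)_p=d(p,q)-(x|p)_q\leq d(p,u)+\|f\|+b+2\delta<d(p,u)+2\|f\|.\]
This proves (3), and (4) follows from (2) and (3).
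\end{proof}

A path in the Cayley graph need not pass near a given mark of its endpoints. However, avoiding a mark takes time.

\begin{lemma}\label{cross}
For every $\eta>0$ there is a number $D=D(\eta)$ with the following property. Let $p=x_0,\dots,x_n=q$ be a path in the Cayley graph. To each $5$-mark $u$ of $(p,q)$ one can assign a time $t(u)$, non-decreasing in the position of $u$, such that $|x_{t(u)}^{-1}u|\leq D$ with at most $\eta n$ exceptions.
\end{lemma}

\begin{proof}
Let $t=t(u)$ be the last time with $(x_t|q)_p\leq d(p,u)-\|f\|$, or $t=0$ if there is none. Let $t'$ be the first time after $t$ with $(x_{t'}|q)_p\geq d(p,u)+2\|f\|$, or $t'=n$ if there is none. By Lemma \ref{marks}(3), $u$ is a $6$-mark of $(x_t,x_{t'})$.

If $t<s<t'$, then the position of $u$ lies in an interval of length $3\|f\|$ which is determined by $s$. So a given time $s$ arises in this way from at most $\nu_1$ marks. Consequently at most $\eta n$ marks satisfy $t'-t-1\geq\nu_1/\eta$. For every other mark, $x_t^{-1}u$ is a $6$-mark of a pair $(1,y)$ with $|y|\leq\nu_1/\eta+1$. There are finitely many such pairs, each with finitely many marks, and we let $D$ be an upper bound for the word lengths of these marks.
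\end{proof}

It follows that few elements share many marks with a pair which is known in advance.

\begin{lemma}\label{predict}
For every $\eta\in(0,1)$ there are $c,C>0$ with the following property. For all $p,y\in G$ and $j\geq1$, at most $Ce^{(v-c)j}$ elements $w$ of length $j$ are such that $(p,pw)$ and $(p,y)$ have at least $\eta j$ common $5$-marks. The same holds for the pairs $(pw,p)$ and $(y,p)$.
\end{lemma}

\begin{proof}
Put $D=D(\eta/2)$ and $\alpha=\eta/(4\beta(D))$. We may assume that $j$ is large. At least $\eta j/2$ of the common marks are within word distance $D$ of a word geodesic between $p$ and $pw$. Each vertex of this geodesic accounts for at most $\beta(D)$ of them. Hence some common mark $u$ is within word distance $D$ of a vertex whose word distance from $p$ exceeds $\alpha j$. Then $|u^{-1}pw|\leq(1-\alpha)j+D$.

By Lemma \ref{marks}(1) we have $d(p,u)\leq Lj+\|f\|$. As $u$ is a mark of a pair which does not depend on $w$, Lemma \ref{marks}(2) leaves at most $\nu(2Lj+2\|f\|+1)$ possibilities for $u$. For each of them there are at most $\beta((1-\alpha)j+D)$ possibilities for $w$. Since $v>0$, the lemma follows.
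\end{proof}

We can now show that for most elements, the number of marks is proportional to the word length.

\begin{proposition}\label{many}
There is a number $\epsilon\in(0,1)$ such that the set of all $g\in G$ for which $(1,g)$ has fewer than $\epsilon|g|$ $3$-marks is negligible.
\end{proposition}

\begin{proof}
We choose below first a number $\eta\in(0,1)$ and then a large integer $R$. Let $|g|=n\geq R$ and put $r=\lfloor n/R\rfloor$. The intervals $[(i-1)R,iR]$ with $1\leq i\leq r$ are called \emph{windows}. A window is \emph{rich} for $g$ if it contains times $s<t$ such that $(g_s,g_t)$ has at least $\eta R$ $1$-marks. Otherwise it is \emph{poor}.

\smallskip
{\bf Claim:} There is a choice of $\eta$ such that for every large $R$, the elements with at least $r/2$ poor windows form a negligible set.
\smallskip

In the proof of the claim, $C$ denotes constants which do not depend on $\eta,R,n$. Let $E_n$ be the set of these elements of length $n$. Put $m=\lceil r/2\rceil$, so that $n\leq3mR$. For $g\in E_n$ choose two times $s_i<t_i$ in each of the first $m$ poor windows. There are at least $(R^2/2)^m$ such choices. The chosen times cut the geodesic of $g$ into subwords,
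\[g=w_0w_1\cdots w_{2m},\qquad w_{2i-1}=g_{s_i}^{-1}g_{t_i}.\]
Define $h$ and $u_1,\dots,u_{2m}$ from these subwords as in (\ref{product}). Then $|h|\leq n+Cm$. We bound the number of choices of $g$ and of the times which lead to a given $h$.

By Lemma \ref{marks}(2), the pair $(1,h)$ has at most $CmR$ $0$-marks. The positions of the $u_j$ are increasing, so there are at most $\binom{CmR}{m}\leq(eCR)^m$ possibilities for the sequence $u_1,u_3,\dots,u_{2m-1}$.

The marks with even index are cheaper to specify. Write $\hat w_{2i-1}=aw_{2i-1}a'$ and put $x=u_{2i-1}fa$ and $x'=xw_{2i-1}$. Then $(x|h)$ is within $C$ of $\|u_{2i-1}\|$, and $(x'|h)$ is within $C$ of $\|u_{2i}\|$. Consider the $0$-marks of $(1,h)$ with position in $[\|u_{2i-1}\|,\|u_{2i}\|]$. By parts (2) and (3) of Lemma \ref{marks}, all but $C$ of them are $1$-marks of $(x,x')$. This pair is a translate of $(g_{s_i},g_{t_i})$, and the window is poor. So there are at most $\eta R+C\leq2\eta R$ such marks, provided that $R$ is large. Thus if we list the $0$-marks of $(1,h)$ of position at least $\|u_{2i-1}\|$ in the order of their positions, then $u_{2i}$ is among the first $2\eta R$ of them.

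The element $h$ and the marks $u_j$ determine the elements $\hat w_j$, and each $\hat w_j$ determines $w_j$ up to four possibilities. The $w_j$ determine $g$, and their lengths determine the chosen times. Therefore
\[\#E_n\cdot(R^2/2)^m\leq\beta(n+Cm)\,(eCR)^m\,(2\eta R)^m\,4^{2m+1}.\]
The powers of $R$ cancel. By submultiplicativity we get $\#E_n\leq(C'\eta)^m\beta(n)$ for a number $C'\geq1$ which does not depend on $\eta,R,n$. Put $\eta=1/(2C')$. As $m\geq n/(3R)$, the claim follows.

\smallskip
Now let $\epsilon=\eta/200$. It remains to count the elements $g$ of length $n$ which have more than $r/2$ rich windows although $(1,g)$ has fewer than $\epsilon n$ $3$-marks.

Let $s<t$ be times in a rich window as in the definition. Apply Lemma \ref{marks}(4) to $(g_s,g_t)$ with $x=1$, and then to $(1,g_t)$ with $x=g$. For large $R$ we find that $(g_s,g_t)$ has at least $\eta R/4$ $3$-marks in common with one of the three pairs
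\[{\rm i)}\ (1,g),\qquad{\rm ii)}\ (g_s,1),\qquad{\rm iii)}\ (g,g_t).\]
We assign to the window a corresponding \emph{type}.

Let $D=D(\eta/8)$ and assume that $R>2D$. For a window of type i), at least $\eta R/8$ of the $3$-marks of $(1,g)$ are within word distance $D$ of the corresponding subpath of $(g_t)$. Since this path is a word geodesic, a given mark arises from at most two windows. So the number of windows of type i) is at most $16\epsilon n/(\eta R)\leq r/6$. Hence at least $r/6$ windows are of type ii), or at least $r/6$ windows are of type iii).

Suppose that the $i$-th window is of type ii) and that $g_{(i-1)R}$ is given. Lemma \ref{marks}(2) shows that $t-s\geq\eta R/(2\nu L)$ for large $R$. Once $s$ and $t$ are chosen, there are at most $\beta(s-(i-1)R)$ possibilities for $g_s$. By Lemma \ref{predict}, applied with $\eta/4$, there are then at most $Ce^{(v-c)(t-s)}$ possibilities for $g_t$. Finally there are at most $\beta(iR-t)$ possibilities for $g_{iR}$. Summing over $s$ and $t$, we find a number $c_1\in(0,v)$ which does not depend on $R$ such that for large $R$ there are at most $e^{(v-c_1)R}$ possibilities for $g_{iR}$.

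For an arbitrary window the number of possibilities is at most $\beta(R)$. Fix $R$ so large that in addition $\beta(R)\leq e^{(v+c_1/12)R}$ and $2\leq e^{c_1R/24}$. There are at most $2^r$ choices for the set of windows of type ii). Choosing $g_R,g_{2R},\dots,g_{rR},g$ in this order, we see that at most
\[2^r\,e^{(v+c_1/12)rR-c_1rR/6}\,\beta(R)\leq\beta(R)\,e^{(v-c_1/24)n}\]
elements have at least $r/6$ windows of type ii).

For type iii) we read the geodesic backwards, that is, we choose the points $g^{-1}g_{rR},\dots,g^{-1}g_R,g^{-1}$ in this order. In a window of type iii), the pairs $(g^{-1}g_s,g^{-1}g_t)$ and $(1,g^{-1}g_t)$ have at least $\eta R/4$ common $3$-marks. The second statement of Lemma \ref{predict} therefore gives the same bound.
\end{proof}

To control $\beta(n)$ up to a bounded factor, we need elements which have many marks near their end on every scale. Let $\epsilon$ be as in Proposition \ref{many}. Call $w$ \emph{bad for $p$} if fewer than $\epsilon|w|/2$ elements are at the same time $3$-marks of $(p,pw)$ and $4$-marks of $(1,pw)$.

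Let $w$ be bad for $p$ and of large length $j$. Either $w$ belongs to the negligible set of Proposition \ref{many}, or by Lemma \ref{marks}(4), the pairs $(p,pw)$ and $(p,1)$ have at least $\epsilon j/4$ common $4$-marks. By Lemma \ref{predict}, there are thus $c,C>0$ such that for every $p$, at most $Ce^{(v-c)j}$ elements of length $j$ are bad for $p$. Choose $j_0\geq1$ with
\begin{equation}\label{tail}
\sum_{j\geq j_0}Ce^{-cj}\leq\tfrac12 .
\end{equation}
Call $g$ \emph{regular} if there is no factorization $g=pw$ with $|g|=|p|+|w|$ and $|w|\geq j_0$ in which $w$ is bad for $p$.

\begin{lemma}\label{regular}
There is a number $C_1>0$ such that for every $n$, at most $C_1e^{vn}$ elements of length $n$ are regular.
\end{lemma}

\begin{proof}
We first show that for every $C_0>0$ there is a number $\Delta_0$ with the following property. If $g,g'$ are regular of the same length $n$ and $(g|g')\geq\|g\|-C_0$, then $\Delta=\|g'\|-\|g\|$ is at most $\Delta_0$.

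Assume that $\Delta$ is large and put $j=\lfloor\Delta/(4L)\rfloor$. Then $j_0\leq j\leq n$. By regularity, there is a set $U$ of at least $\epsilon j/2$ elements which are $3$-marks of $(g_{n-j},g)$ and $4$-marks of $(1,g)$. By Lemma \ref{marks}(1), each $u\in U$ satisfies $\|u\|\geq\|g\|-\Delta/2$. Since $(g|g')\geq\|g\|-C_0$, parts (2) and (3) of Lemma \ref{marks} show that $g'$ is $5$-ahead of all but a bounded number of the elements of $U$.

Next we find a vertex $x$ on the geodesic of $g'$, of word distance at most $j'=\lceil6\nu\Delta/\epsilon\rceil$ from $g'$, which is $5$-behind every $u\in U$. If $j'\geq n$ we take $x=1$. Otherwise let $x=g'_{n-j'}$. By regularity of $g'$, this vertex is $3$-behind at least $3\nu\Delta$ of the $4$-marks of $(1,g')$. One of them has position at most $\|g'\|-3\Delta+1$. As $x$ is not ahead of this mark, Lemma \ref{marks}(3) gives
\[(x|g')\leq\|g'\|-3\Delta+1+2\|f\|\leq\|g\|-\Delta .\]
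Together with (\ref{hyp}) and $(g|g')\geq\|g\|-C_0$, this implies $(x|g)\leq\|g\|-\Delta+\delta$. By Lemma \ref{marks}(3), $x$ is $5$-behind every $u\in U$.

So all but boundedly many elements of $U$ are $5$-marks of both $(g_{n-j},g)$ and $(x,g')$. The cardinality of $U$ is at least a fixed multiple of $j+j'$. By Lemma \ref{cross} there is a number $D$, not depending on $\Delta,g,g'$, such that some $u\in U$ is within word distance $D$ of a vertex $g_s$ with $s\geq n-j$ and also of a vertex $g'_t$. Then $t\geq s-2D$, and hence $|g^{-1}g'|\leq2j+4D$. We conclude that
\[\Delta\leq d(g,g')\leq\Delta/2+4LD,\]
which bounds $\Delta$.

Now let $w_0,\dots,w_{m-1}$ be regular of length $n$, let $w_m=1$ and define $h$ by (\ref{product}). Write $\hat w_0=aw_0a'$. Since $\hat w_0$ is a $0$-mark of $(1,h)$, the difference $\|w_0\|-(w_0|a^{-1}h)$ is uniformly bounded. Fix $h,a,a'$. By (\ref{hyp}), any two candidates $g,g'$ for $w_0$ with $\|g\|\leq\|g'\|$ satisfy $(g|g')\geq\|g\|-C_0$ for a uniform $C_0$. By the above, the position of the mark $\hat w_0$ is confined to an interval of bounded length. Lemma \ref{marks}(2) now shows that $h$ determines $w_0$ up to at most $C$ possibilities, where $C$ does not depend on $n$ and $m$.

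We repeat this with $(\hat w_0f)^{-1}h$, and so on. If $\rho(n)$ is the number of regular elements of length $n$, then after enlarging $C$ we obtain
\[\rho(n)^m\leq C^m\beta(m(n+C)).\]
Taking $m$-th roots and letting $m\to\infty$ gives $\rho(n)\leq Ce^{v(n+C)}$.
\end{proof}

It remains to deduce the four parts of the Theorem.

\medskip
\emph{Part (1).} Put $\lambda=\epsilon/(4\nu)$. By Proposition \ref{many}, it suffices to count the elements $g$ of large length $n$ with $\ell(g)\leq\lambda n$ for which $(1,g)$ has at least $\epsilon n$ $3$-marks.

Write $P=(g|g^{-1})$, so that $(g^2|g)=\|g\|-P$. By (\ref{trans}) we have $\|g\|-2P\leq\lambda n+4\delta$. Hence at most $\epsilon n/3$ marks have their position between $P-2\|f\|$ and $\|g\|-P+\|f\|$. By Lemma \ref{marks}(3), each of the other marks is a $4$-mark of $(1,g^{-1})$ or of $(g^2,g)$. One of these two cases occurs for at least $\epsilon n/3$ marks. Let $D=D(\epsilon/12)$.

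In the first case, at least $\epsilon n/6$ marks are within word distance $D$ of both of the word geodesics $(g_i)$ and $(g^{-1}g_{n-i})$. These geodesics both issue from $1$. So there are at least $\epsilon n/(6\beta(D))$ indices $i$ with
\begin{equation}\label{fold}
|g_i^{-1}g^{-1}g_{n-i}|\leq4D .
\end{equation}
In the second case we use the geodesics $(g_i)$ and $(gg_{n-i})$, which both end at $g$. After replacing $i$ by $n-i$ we reach the same conclusion.

Thus there is a fixed $\alpha>0$ such that (\ref{fold}) holds for two indices $i,i'$ with $i'-i\geq\alpha n$ which lie in the same half of $[0,n]$. The times $i,i',n-i',n-i$ cut the geodesic of $g$ into five subwords. By (\ref{fold}), the subword on $[i,i']$ is determined by the subword on $[n-i',n-i]$ up to $\beta(4D)^2$ possibilities. The four subwords other than the one on $[i,i']$ have total length at most $(1-\alpha)n$, and there are at most $(n+1)^2$ choices of $i,i'$. So these elements $g$ form a negligible set.

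\medskip
The remaining parts do not refer to $X$. By Theorem 1.2 of \cite{O16}, we may therefore assume from now on that the action is acylindrical and non-elementary. We use the following standard properties of such an action.
\begin{itemize}
\item Every loxodromic element is WPD, and the translation lengths of loxodromic elements have a positive lower bound \cite{B08}.
\item The centralizer of a loxodromic element contains a cyclic subgroup generated by a loxodromic element whose index is at most a uniform constant $T$ (Section 6 of \cite{O16}).
\item An infinite normal subgroup contains infinitely many pairwise independent loxodromic elements (Theorem 1.1 and Lemma 7.1 of \cite{O16}).
\end{itemize}

\medskip
\emph{Part (2).} Let $N$ be an infinite normal subgroup, and let $Q\subset G$ consist of one shortest element from each coset of $N$. We have to show that $Q$ is negligible. By Proposition \ref{many}, it suffices to bound the set $Q_n$ of all $g\in Q$ of large length $n$ for which $(1,g)$ has at least $\epsilon n$ $3$-marks.

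Put $D=D(\epsilon/2)$ and $A'=2\kappa+LD$. Choose four pairwise independent loxodromic elements of $N$. Let $A_1\geq2A'+2\delta$ be such that the Gromov product of powers of two different ones among them is at most $A_1-\delta$. Let $Z$ consist of one power $z$ of each of them with $\|z\|\geq10A_1$, and let $l$ be the largest word length of an element of $Z$.

Let $g\in Q_n$. For at least $\epsilon n/2$ marks $u$, the vertex $x=g_{t(u)}$ from Lemma \ref{cross} satisfies $d(x,u)\leq LD$ and hence $(1|g)_x\leq A'$. By Lemma \ref{marks}(2) there is a fixed $\alpha>0$ such that we can select $r=\lceil\alpha n\rceil$ of these marks whose positions differ from each other, and from $0$ and $\|g\|$, by at least $10A_1+2LD$. This gives vertices
\[1=x_0,\ x_1,\dots,x_r,\ x_{r+1}=g\]
which occur in this order on the geodesic of $g$ and satisfy $\|x_{i+1}\|\geq\|x_i\|+10A_1$. By (\ref{hyp}), $d(x_i,x_{i+1})$ exceeds $\|x_{i+1}\|-\|x_i\|$ by at most $2A'+2\delta$. Hence these vertices form an $A_1$-chain.

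Put $w_i=x_i^{-1}x_{i+1}$. For $1\leq i\leq r$ choose $z_i\in Z$ such that
\[(w_{i-1}^{-1}|z_i)\leq A_1,\qquad(w_i|z_i^{-1})\leq A_1,\qquad(w_i|z_i)\leq A_1 .\]
This is possible because each condition excludes at most one element of $Z$. For $I\subset\{1,\dots,r\}$, let $h_I$ be obtained from the product $g=w_0w_1\cdots w_r$ by inserting $z_i$ in front of $w_i$ for every $i\in I$. The partial products of this expression again form an $A_1$-chain.

The map $(g,I)\mapsto h_I$ is injective. Indeed, $h_I\in gN$, so $h_I$ determines $g$. Suppose that $h_I=h_J$ and that the smallest index $i$ at which $I$ and $J$ differ belongs to $I$. After cancelling the common initial factors, we obtain an element $y$ with one expression which begins with $z_i$ and another which begins with $w_i$. By (\ref{chain}), both $(z_i|y)$ and $(w_i|y)$ are at least $9A_1-2\delta$. In view of (\ref{hyp}), this contradicts $(w_i|z_i)\leq A_1$.

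Using only sets $I$ with $m=\lfloor r/(2\beta(l))\rfloor$ elements, we find
\[\#Q_n\cdot(2\beta(l))^m\leq\#Q_n\cdot\binom rm\leq\beta(n+ml)\leq\beta(n)\beta(l)^m .\]
So $\#Q_n\leq2^{-m}\beta(n)$. As $m$ grows linearly with $n$, the set $Q$ is negligible.

\medskip
\emph{Part (3).} By successively removing bad suffixes, every $g$ can be written as $g=pw_1\cdots w_m$ with $m\geq0$, where the word lengths add up, $p$ is regular, and each $w_i$ has length at least $j_0$ and is bad for $pw_1\cdots w_{i-1}$. By Lemma \ref{regular} and (\ref{tail}), the number of elements of length $n$ is therefore at most
\[C_1e^{vn}\sum_{m\geq0}\Bigl(\sum_{j\geq j_0}Ce^{-cj}\Bigr)^m\leq2C_1e^{vn}.\]
Summing over the lengths shows that $\beta(n)e^{-vn}$ is bounded.

\medskip
\emph{Part (4).} For the lower bound, consider the elements $\hat wf$ with $|w|\leq n$. There are at least $\beta(n)/4$ of them, and their length exceeds $n$ by at most a constant. They have infinite order, since the partial products of $\hat wf\hat wf\cdots$ form an $A$-chain. Suppose that $r$ distinct ones $h_1,\dots,h_r$ are conjugate. Put $h=h_1$ and write $h_s=y_s^{-1}hy_s$.

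For $1\leq i\leq J$, the estimate (\ref{chain}) shows that $h_s^if^{-1}$ is a $0$-mark of $(1,h_s^J)$. So $h^iy_sf^{-1}$ is a $0$-mark of $(y_s,h^Jy_s)$. These $rJ$ elements are pairwise distinct, because $h^iy_s=h^{i'}y_{s'}$ implies $h_s=h_{s'}$. Apply Lemma \ref{marks}(4) first with $x=1$ and then with $x=h^J$. The number of marks of $(y_s,1)$ and of $(h^J,h^Jy_s)$ does not depend on $J$. So up to a number of exceptions which is bounded independently of $J$, our $rJ$ elements are $2$-marks of $(1,h^J)$. This pair has at most $\nu(J\|h\|+1)$ such marks. Letting $J\to\infty$ gives $r\leq\nu L|h|$, and the lower bound follows.

For the upper bound we count the conjugacy classes whose shortest element $g$ has length exactly $n$. By part (1), we may assume that $g$ is loxodromic. The conjugates $g_t^{-1}gg_t$ with $0\leq t<n$ all have length $n$. If none of them occurs for more than $2T$ values of $t$, then the class contains at least $n/(2T)$ elements of length $n$. There are at most $2T\beta(n)/n$ such classes.

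Otherwise some conjugate $g'$ occurs for $T+1$ times $t_0<\dots<t_T$ with $t_T-t_0\leq n/2$. The elements $g_{t_0}^{-1}g_{t_i}$ are distinct and centralize $g'$. Two of them lie in the same left coset of the cyclic subgroup of index at most $T$. Hence $g'$ commutes with a loxodromic element $z=g_{t_i}^{-1}g_{t_k}$ of length at most $n/2$. The bound on the index and the lower bound on translation lengths imply that the centralizer of $z$ contains at most $Cn$ elements of length $n$, for a uniform constant $C$. So there are at most $Cn\beta(n/2)$ classes of this kind.

By part (3), the number of classes of minimal length $n$ is thus at most a constant multiple of $e^{vn}/n$. Summing over the lengths gives the upper bound for $\gamma(n)$, and the proof of the Theorem is complete.

\end{document}
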